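# Open homomorphisms of pro-Σ Galois groups of number fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every number field $K$ there is an explicit constant $c(K)$ with the following property. If $\Sigma$ consists of $2$ and at least $c(K)$ odd primes, then every open homomorphism from the maximal pro-$\Sigma$ Galois group of $K$ to that of any number field is induced by a unique field embedding. Thus Uchida's conjecture requires only finitely many primes. The same conclusion holds for suitable virtually pro-$\ell$ Galois groups, and for maximal pro-$\ell$-by-cyclotomic Galois groups.

## 1. Introduction

Let $K$ and $L$ be number fields inside $\overline{\mathbb Q}$, let $G_K$ be the absolute Galois group of $K$, and let $\Omega/L$ be a Galois extension. A continuous homomorphism $\sigma:G_K\to \mathrm{Gal}(\Omega/L)$ is *induced* by a field embedding $\iota:\Omega\to\overline{\mathbb Q}$ if
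$$g\circ\iota=\iota\circ\sigma(g)\qquad (g\in G_K).$$
In that case $\iota(L)\subset K$, and $\sigma$ is *open*, meaning that it has open image. One asks how large $\Omega$ must be for every open homomorphism to be of this form.

For isomorphisms, the theorem of Neukirch and Uchida [7, 12] shows that solvably closed fields are large enough, and much smaller fields are now known to suffice. Saïdi and Tamagawa [11] treat solvable extensions of bounded derived length. Karshon and Shusterman [3] recover a number field from its maximal pro-$\ell$-by-cyclotomic Galois group. The recent preprint [14] treats, among others, maximal pro-$2$ extensions.

Homomorphisms are harder, since they may kill inertia groups. Uchida [13] conjectured in 1981 that every open homomorphism is induced by an embedding when $\Omega$ is solvably closed, and he proved this for $K=\mathbb Q$. Hoshi [2] proved it for homomorphisms that respect the full cyclotomic character. The conjecture was proved in [9], and versions for bounded derived length are due to Mao and Saïdi [6] and to Mao [5]. In all of these results $\Omega$ contains every root of unity, and its degree is divisible by every prime. The proof in [9] varies an auxiliary prime over an infinite set and ends with Hoshi's criterion. So it leaves open the case of the maximal pro-$\Sigma$ extension $L^\Sigma$ of $L$, where $\Sigma$ is a proper subset of the primes.

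We prove that finitely many primes are enough. Put
$$c(K)=9[K:\mathbb Q]^4+\dim_{\mathbb F_2}Cl_K/2Cl_K,$$
where $Cl_K$ is the class group. *If $\Sigma$ contains $2$ and at least $c(K)$ odd primes, then for every $L$, every open homomorphism $\mathrm{Gal}(K^\Sigma/K)\to\mathrm{Gal}(L^\Sigma/L)$ is induced by a unique embedding* (Theorem 5.1). The odd primes are arbitrary. In particular, any infinite $\Sigma$ containing $2$, however sparse, works for all $K$ and $L$ at once. The result follows from Theorem 4.2, in which $\Omega$ need only contain a certain number field and have no cyclic extension of one prime degree $\ell$. We do not settle the case $\Sigma=\{2\}$.

The partial correspondence of primes in Section 3 is that of Neukirch and Uchida [7, 13], adapted to a single prime $\ell$. Several features of the proof appear in [9]: the reduction to the target field $\mathbb Q$, the plan of first matching residue characteristics, and the use of ranks of matrices of $\ell$-adic logarithms to test additive characters, averaged over decomposition groups, at Frobenius elements.

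What is new is the way residue characteristics are matched. We form a composite of $p$-extensions of $\mathbb Q$, each with a prescribed completion at its own prime $p$ and split at the other chosen primes. If many residue characteristics failed to match, this field would produce an additive character vanishing at too many primes. Roy's theorem [10] bounds the number of such primes independently of the degree of the auxiliary field. The proof uses neither the Neukirch–Uchida theorem nor the results of [2] and [9].

## 2. A vanishing lemma

Fix a prime $\ell$ and an embedding $\overline{\mathbb Q}\subset\overline{\mathbb Q}_\ell$. Let $\log$ be the $\ell$-adic logarithm and $\chi$ the $\ell$-adic cyclotomic character. Homomorphisms are continuous, and primes are finite. For a prime $v$ of $\overline{\mathbb Q}$, let $D_v\supset I_v$ be its decomposition and inertia groups in $G_{\mathbb Q}$. A Dirichlet character is regarded as a character of $G_{\mathbb Q}$. It *splits* at $p$ if it is trivial on the decomposition groups above $p$.

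Let $\Lambda$ be the $\overline{\mathbb Q}$-span in $\overline{\mathbb Q}_\ell$ of $1$ and the logarithms of nonzero algebraic numbers. We use two transcendence theorems.

* (Baker–Brumer [1].) Logarithms of algebraic numbers that are linearly independent over $\mathbb Q$ are linearly independent over $\overline{\mathbb Q}$.
* (Roy [10, Corollary 1]; see also [4, §2.2].) Let $M$ be a $d\times s$ matrix with entries in $\Lambda$, where $d,s>0$. Let $\vartheta$ be the least value of $s'/d'$ over all block decompositions
$$AMB=\begin{pmatrix}M'&0\\ *&M''\end{pmatrix},\qquad A\in GL_d(\overline{\mathbb Q}),\quad B\in GL_s(\overline{\mathbb Q}),$$
with $M'$ of size $d'\times s'$, $0<d'\le d$, $0\le s'\le s$. Then $\operatorname{rank}M\ge d\vartheta/(1+\vartheta)$.

The following known consequence is the form we need.

**Lemma 2.1.** *Let $t_1,\dots,t_d\in\overline{\mathbb Q}_\ell$ be linearly independent over $\overline{\mathbb Q}$. Then the solutions $x\in\Lambda^d$ of $\sum t_jx_j=0$ form a $\overline{\mathbb Q}$-space of dimension at most $d(d-1)$.*

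*Proof.* We use induction on $d$, the case $d=0$ being trivial. Let the columns of $M$ be $s>0$ independent solutions. Then $\operatorname{rank}M\le d-1$, so $\vartheta\le d-1$. Take a block decomposition with $s'\le(d-1)d'$. The columns of $M''$ are independent over $\overline{\mathbb Q}$. They are annihilated by the last $d-d'$ entries of $(t_1,\dots,t_d)A^{-1}$, which are also independent. By induction $s-s'\le(d-d')(d-1)$, and the bound follows. ∎

Let
$$\mathcal H=\varinjlim_F\ \mathrm{Hom}(G_F,\mathbb Q_\ell)\otimes_{\mathbb Q_\ell}\overline{\mathbb Q}_\ell ,$$
where $F$ runs over all number fields. The transition maps are injective. The group $G_{\mathbb Q}$ acts by $(g\eta)(x)=\eta(g^{-1}xg)$, and its orbits are finite. Write $e_v\eta$ for the average of $\eta$ over $D_v$.

Let $v\nmid\ell$. Every $\eta\in\mathcal H$ is unramified at $v$, by local class field theory. Hence there is a unique number $\langle\eta,v\rangle$ such that
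$$\eta=\langle\eta,v\rangle\log\chi$$
on an open subgroup of $D_v$. We have $\langle g\eta,gv\rangle=\langle\eta,v\rangle$, and therefore $\langle e_v\eta,v\rangle=\langle\eta,v\rangle$.

Suppose $\eta$ is defined on $G_F$, where $F/\mathbb Q$ is Galois with group $\Gamma$. View $\eta$ as a function on idèles by the Artin map. Its restriction to $(\mathcal O_F\otimes\mathbb Z_\ell)^*$ has the form
$$u\mapsto\sum_{\gamma\in\Gamma}c_\gamma\log\gamma(u).$$
We call the $c_\gamma$ the *weights* of $\eta$. The coefficient $\mathrm{wt}(\eta)=c_1$ does not depend on $F$, and $c_\gamma=\mathrm{wt}(\gamma\eta)$. Since $Cl_F$ is finite, $\eta$ is determined by its weights. For the same reason, a family $(c_\gamma)$ occurs if and only if the displayed map kills $\mathcal O_F^*$.

Let $\mathfrak p$ be the prime of $F$ below $v\nmid \ell$, and write $\mathfrak p^h=(\pi)$ with $h>0$. The reciprocity law gives $h\,\eta(\mathrm{Frob}_{\mathfrak p})+\sum c_\gamma\log\gamma(\pi)=0$. Thus
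$$\langle\eta,v\rangle=0\iff\sum_{\gamma\in\Gamma} c_\gamma\log\gamma(\pi)=0.\tag{$*$}$$

**Lemma 2.2.** *Let $v_1,\dots,v_s$ lie above distinct rational primes, all different from $\ell$. Let $\eta_1,\dots,\eta_s\in\mathcal H$ have all their weights in one $\overline{\mathbb Q}$-subspace of $\overline{\mathbb Q}_\ell$ of dimension at most $d$. If*
$$\langle\eta_i,v_i\rangle=0\quad\text{and}\quad e_{v_i}\eta_i\ne0\qquad(1\le i\le s),$$
*then $s\le d(d-1)$.*

*Proof.* We may assume the subspace has a basis $t_1,\dots,t_d$. Choose one field $F$ as above for all the $\eta_i$, and let $\mathfrak p_i^{h_i}=(\pi_i)$ correspond to $v_i$. Write $\mathrm{wt}(\gamma\eta_i)=\sum_jt_jb_{ij\gamma}$ with $b_{ij\gamma}\in\overline{\mathbb Q}$. Let $U\subset F^*$ be the group of elements that are units above $\ell$, and put
$$\xi_{ij}=\sum_\gamma b_{ij\gamma}\otimes\gamma(\pi_i)\in\overline{\mathbb Q}\otimes U,\qquad x_i=(\log\xi_{ij})_j\in\Lambda^d .$$
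By $(*)$, each $x_i$ solves the equation of Lemma 2.1. It remains to show that the $x_i$ are linearly independent over $\overline{\mathbb Q}$.

By Baker–Brumer, $\log$ is injective on $\overline{\mathbb Q}\otimes U$. The divisor of $\xi_{ij}$ is supported on the conjugates of $\mathfrak p_i$, and these sets are disjoint for distinct $i$. So it suffices to find, for each $i$, some $\xi_{ij}$ with nonzero divisor. If $\Gamma_i\subset\Gamma$ is the stabilizer of $\mathfrak p_i$, then
$$\sum_jt_j\operatorname{ord}_{\gamma\mathfrak p_i}(\xi_{ij})=h_i\sum_{\delta\in\Gamma_i}\mathrm{wt}(\gamma\delta\eta_i)=h_i\,|\Gamma_i|\,\mathrm{wt}(\gamma e_{v_i}\eta_i).$$
This is nonzero for some $\gamma$, because $e_{v_i}\eta_i\neq0$. ∎

**Lemma 2.3.** *Let $\theta$ be an odd Dirichlet character, and $F$ the field it cuts out. There is an $\eta_\theta\in\mathcal H$, defined on $G_F$, with weights $c_\gamma=\theta(\gamma)$. It satisfies $g\eta_\theta=\theta(g)\eta_\theta$ for $g\in G_{\mathbb Q}$. If $w$ lies above $p\ne\ell$, then $\langle\eta_\theta,w\rangle\ne0$ if and only if $\theta$ splits at $p$.*

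*Proof.* The field $F$ is CM, so $u/\bar u$ is a root of unity for every unit $u$. Since $\theta$ is odd, $\sum\theta(\gamma)\log\gamma(u)=0$. Thus $\eta_\theta$ exists, and comparing weights gives $g\eta_\theta=\theta(g)\eta_\theta$. If $\theta$ does not split at $p$, then $e_w\eta_\theta=0$, so $\langle\eta_\theta,w\rangle=0$. If $\theta$ splits at $p$, then $e_w\eta_\theta=\eta_\theta\ne0$, and Lemma 2.2 with $d=1$ shows that $\langle\eta_\theta,w\rangle\ne0$. ∎

## 3. Decomposition groups

Call a field *$\ell$-closed* if it has no cyclic extension of degree $\ell$. Such a field contains every Galois $\ell$-extension of each of its subfields. In this section $\Omega/L$ is Galois, $\Omega$ is $\ell$-closed and contains $\mu_\ell$, and $\sigma:G_K\to\mathrm{Gal}(\Omega/L)$ is a homomorphism. Every element of $\Omega$ is an $\ell$-th power in $\Omega$. In particular $\mu_{\ell^\infty}\subset\Omega$, so $\chi$ is defined on $\mathrm{Gal}(\Omega/L)$. For an algebraic field $F$ with a place $w$, we write $F_w$ for the union of the completions of its finite subextensions.

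**Lemma 3.1.** *A nontrivial closed pro-$\ell$ subgroup $C$ of $\mathrm{Gal}(\Omega/L)$ fixes at most one prime of $\Omega$.*

*Proof.* The fixed field $F$ of $C$ contains $\mu_\ell$. Suppose $C$ fixes $w$. Then $w$ is the only prime of $\Omega$ above $w|_F$, so an element of $F$ that is an $\ell$-th power in $F_w$ is an $\ell$-th power in $F$. Suppose $C$ also fixes $w'\ne w$. Then $w'|_F\ne w|_F$. Given $a\in F^*$, choose $b\in F^*$ close to $a$ at $w$ and close to $1$ at $w'$. Both $a/b$ and $b$ are $\ell$-th powers in $F$. Hence $F^*=F^{*\ell}$, which forces $C=1$. ∎

For each prime $v\nmid\ell$ of $\overline{\mathbb Q}$, choose an $\ell$-Sylow subgroup $S_v$ of $D_v\cap G_K$, and put $T_v=S_v\cap I_v$. Then $T_v\cong\mathbb Z_\ell$, and $S_v/T_v\cong\mathbb Z_\ell$ acts faithfully on $T_v$ through $\chi$. Borrowing a term from [9], we call $v$ *active* if $\sigma(T_v)$ is infinite.

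**Lemma 3.2.** *Let $v$ be active. Then $\sigma$ is injective on $S_v$, and $\sigma(S_v)$ fixes a unique prime $w=w(v)$ of $\Omega$. This prime does not divide $\ell$, its inertia group contains $\sigma(T_v)$, and $\chi\circ\sigma=\chi$ on $S_v$.*

*Proof.* The kernel of $\sigma$ on $S_v$ meets $T_v$ trivially. It therefore centralizes $T_v$, and so it is trivial. Put $S=\sigma(S_v)$ and $F=\Omega^S$. Then $\mu_\ell\subset F$, and $\Omega$ is the maximal pro-$\ell$ extension of $F$.

The group $S\cong S_v$ is the absolute Galois group of a maximal prime-to-$\ell$ extension of $K_v$. Hence $H^1(S,\mathbb F_\ell)$ has dimension $2$, and there is a nonzero class $x\in H^2(S,\mathbb F_\ell)$. By local class field theory $x$ dies on every subgroup of index $\ell$, and hence on every proper closed subgroup.

Since $H^1(G_\Omega,\mathbb F_\ell)=0$, the class $x$ inflates to a nonzero element of $Br(F)$. Represent it over a number field in $F$. Over each larger number field in $F$, the places where it is nontrivial form a nonempty finite set, by the Hasse principle. Passing to the inverse limit, we obtain a place of $F$ at which the class is nontrivial. If $w$ is a place of $\Omega$ above it, then $x$ is nonzero on the stabilizer of $w$ in $S$. This stabilizer is therefore all of $S$. As $S$ is infinite, $w$ is a finite prime. It is unique by Lemma 3.1.

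Suppose $w\mid\ell$. Since $Br(F_w)[\ell]\ne0$, the field $F_w$ has degree prime to $\ell$ over some finite extension $k$ of $\mathbb Q_\ell(\mu_\ell)$. Then $F_w^*/F_w^{*\ell}$ contains $k^*/k^{*\ell}$, which has dimension at least $3$. But $F_w^*/F_w^{*\ell}$ is a quotient of $F^*/F^{*\ell}$, which has dimension $2$. Hence $w\nmid\ell$.

The closed commutator subgroup of $S_v$ is open in $T_v$ and maps into the inertia group of $w$. The $\ell$-part of the Galois group of the residue extension at $w$ is $\mathbb Z_\ell$, which is torsion-free. So all of $\sigma(T_v)$ lies in the inertia group. It injects into the $\ell$-part of tame inertia, on which the decomposition group acts through $\chi$. Comparing the two conjugation actions gives $\chi\circ\sigma=\chi$ on $S_v$. ∎

For a prime $p\equiv1\pmod\ell$ we fix an even Dirichlet character $\psi_p$ of order $\ell$. If $\ell$ is odd, we take one of conductor $p$. If $\ell=2$, we take the character of $\mathbb Q(\sqrt p)$. In both cases $\psi_p$ is ramified at $p$ and unramified outside $p\ell$, and its field lies in $\Omega$.

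**Lemma 3.3.** *If $\psi_p\circ\sigma$ is ramified at $v\nmid\ell$, then $v$ is active and $w(v)$ lies above $p$.*

*Proof.* The hypothesis says that $\psi_p$ is nontrivial on $\sigma(T_v)$. If $v$ is active, Lemma 3.2 shows that $\psi_p$ is ramified at $w(v)\nmid\ell$, so $w(v)\mid p$.

Suppose instead that $\sigma(T_v)$ is finite. Let $\tau$ be an element of order $\ell$ in it, with fixed field $F$. Then $\Omega=F(a^{1/\ell})$ for some $a\in F\setminus F^\ell$. The polynomial $X^{\ell^2}-a$ has a root in $\Omega$, so it is reducible over $F$. By Capelli's theorem, $\ell=2$ and $a\in-4F^4$. Thus $\Omega=F(i)$. Since $\tau$ moves $i$, it is not a square, so $\sigma(T_v)=\{1,\tau\}$. Every sum of two squares in $F$ is the norm of a square in $\Omega$, and hence is a square in $F$. It follows that $\sqrt p\in F$. Then $\psi_p(\tau)=1$, a contradiction. ∎

## 4. $\ell$-closed extensions

Let $P$ be a finite set of primes congruent to $1$ modulo $\ell$. These primes are odd. Let $E/\mathbb Q$ be a Galois extension which is either finite or abelian. We say that $E$ is *adapted* to $P$ if the following conditions hold.

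(1) $E$ contains $\mu_{4\ell}$ and an imaginary quadratic field in which every prime of $P$ splits.

(2) For $p\in P$, every character of $G_{\mathbb Q_p}$ of order $p$ is the local component of a character of $\mathrm{Gal}(E/\mathbb Q)$ of order $p$ which splits at all other primes of $P$.

(3) For $p\in P$, the maximal pro-$p$ quotient of a decomposition group of $E/\mathbb Q$ at $p$ is not a quotient of $G_k$ for any finite extension $k$ of $\mathbb Q_r$ with $r\ne p$.

**Lemma 4.1.** *There is a number field adapted to $P$ which is the composite of $\mathbb Q(\mu_{4\ell})$, a quadratic field, and Galois extensions of $\mathbb Q$ of degree $p^3$ for $p\in P$. The field $\mathbb Q^{ab}$ is also adapted to $P$.*

*Proof.* For odd $p$, the maximal pro-$p$ quotient of $G_{\mathbb Q_p}$ is free of rank $2$. So the Heisenberg group of order $p^3$ and exponent $p$ is a Galois group over $\mathbb Q_p$.

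By Neukirch's theorem [8], a solvable group $G$ of odd order is the Galois group of an extension of $\mathbb Q$ with any finitely many prescribed completions, provided their Galois groups embed in $G$. Hence there is a Heisenberg extension $E_p/\mathbb Q$ which has local degree $p^3$ at $p$ and in which the other primes of $P$ split completely. Its characters give (2). It also gives (3): a $p$-extension of $k$ is tame, hence metacyclic, and the Heisenberg group is not metacyclic. The Chinese remainder theorem provides the quadratic field in (1).

The characters just used are defined on $\mathrm{Gal}(\mathbb Q^{ab}/\mathbb Q)$, so $\mathbb Q^{ab}$ satisfies (1) and (2). It satisfies (3) because $\mathbb Z_p^2$ is not a quotient of $G_k$. ∎

**Theorem 4.2.** *Let $K$ be a number field of degree $n$, let $\ell$ be a prime, and let $\rho=\dim_{\mathbb F_\ell}Cl_K/\ell Cl_K$. Let $P$ be a finite set of at least $9n^4+\rho$ primes congruent to $1$ modulo $\ell$, and let $E$ be adapted to $P$. Let $\Omega$ be an $\ell$-closed Galois extension of a number field $L$, with $E\subset\Omega$. Then every open homomorphism $\sigma:G_K\to\mathrm{Gal}(\Omega/L)$ is induced by a unique embedding $\Omega\to\overline{\mathbb Q}$.*

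*Proof.* Let $\Omega_0$ be the maximal pro-$\ell$ extension of $E$. It is $\ell$-closed, Galois over $\mathbb Q$, and contained in $\Omega$. Composing $\sigma$ with restriction gives an open homomorphism
$$\alpha:G_K\to\mathrm{Gal}(\Omega_0/\mathbb Q).$$
Until the end of the proof of Lemma 4.5, the term "active" and the symbol $w(v)$ refer to $\alpha$.

Let $v$ be active. We first show that
$$\alpha(D_v\cap G_K)\ \text{ fixes }\ w(v).\tag{4}$$
The intersection $C$ of $\alpha(D_v\cap G_K)$ with $\mathrm{Gal}(\Omega_0/E)$ is a normal pro-$\ell$ subgroup of $\alpha(D_v\cap G_K)$. So it lies in the Sylow subgroup $\alpha(S_v)$. It is nontrivial, because $\alpha(S_v)$ is neither finite nor abelian. By Lemma 3.1, $w(v)$ is the only prime fixed by $C$, so the normalizer of $C$ fixes it too. This proves (4). It follows that the rational prime below $w(v)$ depends only on the prime of $K$ below $v$.

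Let $\theta$ be an odd Dirichlet character whose field $F$ lies in $\Omega_0$. Then $\eta_\theta$ factors through $\mathrm{Gal}(\Omega_0/F)$, and we may form $\eta_\theta^\alpha=\eta_\theta\circ\alpha\in\mathcal H$. It satisfies
$$g\eta_\theta^\alpha=\theta(\alpha(g))\,\eta_\theta^\alpha\qquad(g\in G_K).\tag{5}$$
In particular, its weights span a $\overline{\mathbb Q}$-space of dimension at most $n$. If $v$ is active, then $\chi\circ\alpha=\chi$ on $S_v$, and $\log\chi$ is nonzero on every open subgroup of $S_v$. Hence
$$\langle\eta_\theta^\alpha,v\rangle=\langle\eta_\theta,w(v)\rangle,\tag{6}$$
where $w(v)$ is extended in any way to $\overline{\mathbb Q}$.

Let $P_1$ be the set of $p\in P$ that lie below $w(v)$ for some active $v$. For each $p\in P_1$ choose such a prime $v=v_p$.

**Lemma 4.3.** *At most $4n+\rho$ primes of $P$ lie outside $P_1$.*

*Proof.* Let $L_0$ be the fixed field of the image of $\alpha$. The field $L_0(i)$ has at least $\frac12[L_0(i):\mathbb Q]+1$ independent $\mathbb Z_\ell$-extensions, all contained in $\Omega_0$. Under $\alpha$ they pull back to independent $\mathbb Z_\ell$-extensions of a field of degree at most $2n$, and such a field has at most $2n$ of them. Hence $[L_0:\mathbb Q]<4n\le2^{n+1}$.

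The characters $\psi_p$ with $p\in P\setminus P_1$ are linearly independent over $\mathbb F_\ell$. Consider the map $\psi\mapsto\psi\circ\alpha$ on their span. Its kernel has order at most $[L_0:\mathbb Q]$, so it has dimension at most $n$. By Lemma 3.3, its image consists of characters unramified outside $\ell\infty$.

The maximal abelian extension of $K$ unramified outside $\ell\infty$ has a Galois group which is an extension of $Cl_K$ by a quotient of $(\mathcal O_K\otimes\mathbb Z_\ell)^*\times\{\pm1\}^{r_1}$, where $r_1\le n$ is the number of real places. So the image has dimension at most $\rho+2n+n$. ∎

**Lemma 4.4.** *For all but at most $n^4+n$ primes $p\in P_1$, the prime $v_p$ lies above $p$.*

*Proof.* Suppose not. At most $n$ primes of $P$ are less than or equal to $2n$. At most $n$ of the $v_p$ lie above any one rational prime, since they restrict to distinct primes of $K$. So there is a set $B\subset P_1$ with $|B|>n^3$ such that $p>2n$ and $v_p\nmid p$ for all $p\in B$, and the $v_p$ with $p\in B$ lie above distinct rational primes.

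Let $p\in B$. By (4), $\alpha$ maps $D_{v_p}\cap G_K$ into a decomposition group of $E/\mathbb Q$ at $p$. By (3), its image in the maximal pro-$p$ quotient of that group is a proper subgroup, so some character of order $p$ kills it. By (2), there is therefore a character $\beta_p$ of $\mathrm{Gal}(E/\mathbb Q)$ of order $p$ which does not split at $p$, splits at the other primes of $P$, and satisfies
$$\beta_p\circ\alpha=1\ \text{ on }\ D_{v_q}\cap G_K\qquad\text{for all }q\in B.\tag{7}$$
For $q\ne p$, this last property follows from (4).

Let $\varepsilon$ be the character of the imaginary quadratic field in (1). Let $K_1$ be the Galois closure over $\mathbb Q$ of the extension of $K$ cut out by $\varepsilon\circ\alpha$. Put
$$\Delta=\mathrm{Gal}(K_1/\mathbb Q),\qquad\Delta_K=\mathrm{Gal}(K_1/K),$$
and let $\Delta_p$ be the image of $D_{v_p}$ in $\Delta$. The order of $\Delta$ divides $(2n)!$, so no prime of $B$ divides it.

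The group $\Delta$ acts on the characters of $G_{K_1}$. Let $\Delta'$ be the intersection of the stabilizers of the characters $(\beta_p\circ\alpha)|_{G_{K_1}}$ for $p\in B$. Each stabilizer contains $\Delta_K$, which has index $n$ in $\Delta$. So there is a subset $J_0\subset B$ with $|J_0|\le n-1$ whose stabilizers already have intersection $\Delta'$.

Let $R=\mathrm{Ind}_{\Delta_K}^{\Delta'}(\varepsilon\circ\alpha)$. This is a $\overline{\mathbb Q}_\ell$-space of dimension at most $n$. For $p\in B$ put
$$u_p=\sum_{\delta\in\Delta_p\cap\Delta'}\delta\otimes1\in R .$$
Let $k=n(n-1)+1$. Choose successively disjoint subsets $J_1,\dots,J_k$ of $B\setminus J_0$, each with at most $n$ elements, so that the $u_p$ with $p\in J_i$ span the same space as all the $u_p$ with $p\in B\setminus(J_0\cup\dots\cup J_{i-1})$. Since $n-1+kn\le n^3$, some prime $q\in B$ lies in none of $J_0,\dots,J_k$. By construction,
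$$u_q\in\operatorname{span}\{u_p:p\in J_i\}\qquad(1\le i\le k).\tag{8}$$

Now put
$$\beta=\prod_{p\in B\setminus\{q\}}\beta_p,\qquad\theta=\varepsilon\beta,\qquad\eta=\eta_\theta^\alpha .$$
The character $\theta$ is odd, and $q$ is the only prime of $B$ at which it splits. By (6) and Lemma 2.3,
$$\langle\eta,v_q\rangle\ne0,\qquad\langle\eta,v_p\rangle=0\quad(p\in B\setminus\{q\}).\tag{9}$$

We claim that there is a linear map $f:R\to\mathcal H$ such that, for $p\in B$,
$$e_{v_p}\eta\ne0\iff f(u_p)\ne0.\tag{10}$$
Let $\beta'=(\beta\circ\alpha)|_{G_{K_1}}$, let $N$ be its kernel, and let $V\subset\mathcal H$ be the $\beta'$-eigenspace of $G_{K_1}$. By (5), $\eta\in V$. The $\beta_p$ have distinct prime orders and $q\notin J_0$. Hence the stabilizer $G'$ of $\beta'$ in $G_{\mathbb Q}$ is the inverse image of $\Delta'$.

The group $G'/N$ acts on $V$. It is a central extension of $\Delta'$ by the group $G_{K_1}/N$, whose order is prime to $|\Delta'|$. So it splits uniquely as
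$$G'/N=(G_{K_1}/N)\times\Delta' .$$
Let $\Delta'$ act on $V$ through the second factor. By (5), the subgroup $\Delta_K$ acts on $\eta$ through $\varepsilon\circ\alpha$, since the order of $\beta$ is prime to $|\Delta|$. Therefore $f(\delta\otimes1)=\delta\eta$ defines a linear map $f:R\to V$.

Let $\eta_p\in V$ be the average of $\eta$ over $D_{v_p}\cap G'$. Then $e_{v_p}\eta$ is the average of the vectors $g\eta_p$, where $g$ runs over $D_{v_p}/(D_{v_p}\cap G')$. These vectors lie in distinct eigenspaces of $G_{K_1}$. So $e_{v_p}\eta\neq0$ if and only if $\eta_p\ne0$. By (7), the image of $D_{v_p}\cap G'$ in $G'/N$ meets the first factor trivially. Its order thus divides $|\Delta'|$, and it equals $1\times(\Delta_p\cap\Delta')$. Hence $\eta_p=f(u_p)/|\Delta_p\cap\Delta'|$, which proves (10).

By (9) we have $e_{v_q}\eta\ne0$, so $f(u_q)\ne0$. By (8) and (10), each of $J_1,\dots,J_k$ contains a prime $p$ with $e_{v_p}\eta\ne0$. At these $k>n(n-1)$ primes we have $\langle\eta,v_p\rangle=0$. The weights of $\eta$ span a space of dimension at most $n$, so this contradicts Lemma 2.2. ∎

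Let $P_2$ be the set of $p\in P_1$ with $v_p\mid p$. By Lemmas 4.3 and 4.4,
$$|P_2|\ge8n^4-5n>n(n+1).$$
Let $M$ be the field generated over $K$ by $\mu_{4\ell}$ and the $\ell$-th roots of the primes in $P_2$.

**Lemma 4.5.** *If a rational prime $r$ splits completely in $M$, then every $v\mid r$ is active, and $w(v)$ lies above $r$.*

*Proof.* Let $\theta$ be an odd Dirichlet character whose field lies in $\Omega_0$ and which splits at every prime of $P_2$. We show that
$$\theta\circ\alpha=\theta|_{G_K}.\tag{11}$$
For $p\in P_2$, the primes $v_p$ and $w(v_p)$ both lie above $p$, so they are conjugate under $G_{\mathbb Q}$. By (6) there is a root of unity $\zeta_p$ such that
$$\langle\eta_\theta^\alpha-\zeta_p\eta_\theta,\ v_p\rangle=0 .$$
The weights of all the elements $\eta_\theta^\alpha-\zeta_p\eta_\theta$ lie in the span of $1$ and the weights of $\eta_\theta^\alpha$. This space has dimension at most $n+1$. By Lemma 2.2, there is a $p\in P_2$ with
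$$e_{v_p}\eta_\theta^\alpha=\zeta_p\,e_{v_p}\eta_\theta=\zeta_p\eta_\theta .$$
Let $e_\theta$ be the equivariant projection of $\mathcal H$ onto the $\theta$-eigenspace of $G_{\mathbb Q}$. Since $\theta$ splits at $p$, we have $e_\theta e_{v_p}=e_\theta$. Hence $e_\theta\eta_\theta^\alpha=\zeta_p\eta_\theta\ne0$. Applying $e_\theta$ to (5) gives (11).

Now let $r$ split completely in $M$. Then $r\equiv1\pmod{4\ell}$, so $\psi_r$ has conductor $r$. Every $p\in P_2$ is an $\ell$-th power modulo $r$, so $\psi_r$ splits at $p$. Apply (11) to $\varepsilon$ and to $\varepsilon\psi_r$, where $\varepsilon$ is the character of the quadratic field in (1). We obtain $\psi_r\circ\alpha=\psi_r|_{G_K}$. This character is ramified at every $v\mid r$, because $r$ is unramified in $K$. Lemma 3.3 completes the proof. ∎

We return to $\sigma$. A prime that is active for $\alpha$ is active for $\sigma$. By Lemma 3.1, the prime of $\Omega$ attached to it lies above the prime of $\Omega_0$ attached to it. So Lemma 4.5 also holds for $\sigma$, and from now on $w(v)$ denotes the prime of $\Omega$.

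Let $F\subset\Omega$ be a finite Galois extension of $L$ containing $\mu_\ell$. Let $F^\sharp\subset\Omega$ be the maximal abelian extension of $F$ of exponent $\ell$, and put $A=\mathrm{Gal}(F^\sharp/F)$. Choose a number field $K'$, Galois over $\mathbb Q$ and containing $MF$, such that $\sigma(G_{K'})$ fixes $F$. Restriction to $F^\sharp$ gives a homomorphism $\bar\sigma:G_{K'}\to A$.

Each embedding $j:F\to\overline{\mathbb Q}$ gives another such homomorphism,
$$c_j:G_{K'}\to A,\qquad c_j(g)=\tau^{-1}g\tau|_{F^\sharp},$$
where $\tau\in G_{\mathbb Q}$ extends $j$. Since $A$ is abelian, $c_j$ does not depend on $\tau$. Call $j$ *admissible* if $c_j=\bar\sigma$ on some open subgroup. This notion does not depend on $K'$. We claim that $F$ has exactly one admissible embedding.

For existence, let $g\in G_{K'}$, and let $F'/F$ be a finite subextension of $F^\sharp/F$. The maps from $G_{K'}$ to $\mathrm{Gal}(F'/F)$ given by $\bar\sigma$ and by the $c_j$ all factor through one finite elementary abelian $\ell$-quotient of $G_{K'}$. By Chebotarev's theorem, there are a rational prime $r$, split completely in $K'$ and unramified in $F'$, a prime $v\mid r$, and an element $s\in S_v$ having the same image as $g$ in that quotient.

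By Lemma 4.5, there is a $\tau\in G_{\mathbb Q}$ such that $\tau^{-1}v$ lies above $w(v)$. The elements $\sigma(s)$ and $\tau^{-1}s\tau|_\Omega$ both fix $w(v)$. Each generates a pro-$\ell$ group, and they have the same value under $\chi$. Since $\chi$ is injective on the $\ell$-part of the Galois group of the residue extension, they differ by an element of the inertia group. They therefore agree on $F'$. Thus $\bar\sigma(g)$ and $c_j(g)$ agree on $F'$, where $j=\tau|_F$.

There are only finitely many $j$. So, letting $F'$ grow, we find for each $g$ a single $j$ with $\bar\sigma(g)=c_j(g)$. Hence $G_{K'}$ is the union of the finitely many closed subgroups $\{g:\bar\sigma(g)=c_j(g)\}$. One of these has nonempty interior, so it is open, and the corresponding $j$ is admissible.

For uniqueness, suppose $j\ne j'$ are both admissible. After enlarging $K'$ we may assume that $c_j=c_{j'}$ on $G_{K'}$. Let $r$ split completely in $K'$, and let $v\mid r$. The primes of $F$ above $r$ correspond bijectively to the embeddings $F\to K'_v=\mathbb Q_r$. So $j^{-1}v\ne j'^{-1}v$. Choose $x\in F^*$ with valuation $1$ at $j^{-1}v$ and valuation $0$ at $j'^{-1}v$. Then $c_j(I_v)$ moves $x^{1/\ell}$, while $c_{j'}(I_v)$ fixes it. This is a contradiction, and the claim is proved.

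The restriction of an admissible embedding to a smaller field of the same kind is admissible. So the admissible embeddings fit together to give an embedding $\iota:\Omega\to\overline{\mathbb Q}$. Let $h\in G_K$, let $j$ be the admissible embedding of $F$, and put $j'=h\circ j\circ\sigma(h)^{-1}$. For $g$ in a small enough open subgroup we have, on $F^\sharp$,
$$c_{j'}(g)=\sigma(h)\,c_j(h^{-1}gh)\,\sigma(h)^{-1}=\sigma(g).$$
Thus $j'$ is admissible, and so $j'=j$. This gives $h\circ\iota=\iota\circ\sigma(h)$, that is, $\iota$ induces $\sigma$.

Finally, any embedding that induces $\sigma$ restricts to an admissible embedding of each $F$. It must therefore equal $\iota$. ∎

## 5. The maximal pro-$\Sigma$ Galois group of $K$

**Theorem 5.1.** *Let $K$ be a number field, and let $\Sigma$ be a set of primes containing $2$ and at least*
$$c(K)=9[K:\mathbb Q]^4+\dim_{\mathbb F_2}Cl_K/2Cl_K$$
*odd primes. Then for every number field $L$, every open homomorphism*
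$$\mathrm{Gal}(K^\Sigma/K)\to\mathrm{Gal}(L^\Sigma/L)$$
*is induced by a unique embedding $L^\Sigma\to K^\Sigma$. In particular, such a homomorphism exists if and only if $L$ embeds in $K$.*

*Proof.* Take $\ell=2$, and let $P$ consist of $c(K)$ odd primes of $\Sigma$. The number field $E$ of Lemma 4.1 is Galois over $\mathbb Q$, and its degree is divisible only by primes of $\Sigma$. So $E\subset L^\Sigma$. The field $L^\Sigma$ is $2$-closed. By Theorem 4.2, the composite of the given homomorphism with $G_K\to\mathrm{Gal}(K^\Sigma/K)$ is induced by a unique embedding $\iota:L^\Sigma\to\overline{\mathbb Q}$. The image of $\iota$ is fixed by $G_{K^\Sigma}$, so it lies in $K^\Sigma$. Likewise $\iota(L)\subset K$.

Conversely, an embedding $L\to K$ extends to an embedding $L^\Sigma\to K^\Sigma$, and this induces an open homomorphism. ∎

**Theorem 5.2.** *Let $K$ be a number field and $\ell$ a prime. Let $\Omega$ be an $\ell$-closed Galois extension of a number field $L$. In each of the following cases, every open homomorphism $G_K\to\mathrm{Gal}(\Omega/L)$ is induced by a unique embedding:*

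(a) *$\Omega$ contains a certain finite nilpotent extension $E$ of $\mathbb Q$, which depends only on $K$ and $\ell$;*

(b) *$\Omega$ contains all roots of unity.*

*Proof.* By Dirichlet's theorem there is a set $P$ as in Theorem 4.2. Apply that theorem with each of the two fields of Lemma 4.1. ∎

In case (a) one may take for $\Omega$ the maximal pro-$\ell$ extension of $LE$, whose Galois group over $L$ is virtually pro-$\ell$. Case (b) extends the pro-$\ell$-by-cyclotomic theorem of [3] to homomorphisms. It also contains Uchida's conjecture as proved in [9], since a solvably closed field is $\ell$-closed and contains all roots of unity.

**Remark.** We have not tried to optimize $c(K)$. The argument needs more than $n(n+1)$ primes with matching residue characteristics, and Lemma 4.4 provides at most one for each odd prime of $\Sigma$. For this reason it does not give a single finite set $\Sigma$ that works for all $K$.
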